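\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\br}{\bar r}

\begin{document}
\title[Entire and singular solutions of the CKN equation]{Rigidity of entire and singular solutions to the Caffarelli--Kohn--Nirenberg equation\\ in the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of the Euler--Lagrange equation of the Caffarelli--Kohn--Nirenberg inequalities in $\RR^d\setminus\{0\}$, for $d\ge2$ and $2<p<2^*$, in the whole Felli--Schneider symmetry range. Nothing is assumed on the energy, on the intrinsic dimension, or on the behaviour at the origin and at infinity. Every solution is radial, and is either a bubble or a singular solution of Fowler type. The range of parameters is optimal.
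\end{abstract}

\maketitle

\centerline{\textbf{AMS subject classification:} 35J61, 35B33, 35B50, 35B53.}

\section{Introduction}

Throughout the paper $d\ge2$ and
$$
a<a_c:=\frac{d-2}2,\qquad a<b<a+1,\qquad p:=\frac{2d}{d-2+2(b-a)},
$$
so that $p\in(2,2^*)$. The \emph{Caffarelli--Kohn--Nirenberg inequalities} \cite{CKN} read
\begin{equation}\label{CKN}
\Big(\int_{\RR^d}|x|^{-bp}|u|^p\,dx\Big)^{2/p}\le C_{a,b}\int_{\RR^d}|x|^{-2a}|\nabla u|^2\,dx .
\end{equation}
We denote by $\mathcal D^{a,b}_{\rm loc}(\RR^d)$ the space of functions for which both integrals are locally finite. Up to a constant factor, positive extremals of \eqref{CKN} solve
\begin{equation}\label{eq}
\operatorname{div}\big(|x|^{-2a}\nabla u\big)+|x|^{-bp}u^{p-1}=0 .
\end{equation}
Set
$$
\Lambda:=(a_c-a)^2,\qquad \alpha:=\frac{p-2}2\sqrt\Lambda,\qquad n:=\frac{2p}{p-2}=\frac d{1+a-b}>d .
$$
The number $n$ is the \emph{intrinsic dimension}. Equation \eqref{eq} is invariant under the scaling $u\mapsto\lambda^{a_c-a}u(\lambda\,\cdot)$. It is solved by the \emph{bubble}
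$$
\mathcal U(x):=(2p\Lambda)^{\frac1{p-2}}\big(1+|x|^{2\alpha}\big)^{-\frac2{p-2}},
$$
and, away from the origin, by the \emph{Fowler solutions}
\begin{equation}\label{fowler}
u(x)=|x|^{a-a_c}\varphi(\log|x|),\qquad -\varphi''+\Lambda\varphi=\varphi^{p-1},\qquad\varphi>0\ \text{ periodic or constant}.
\end{equation}

Whether there are other solutions depends on the condition
\begin{equation}\label{FS}
\alpha\le\sqrt{\frac{d-1}{n-1}}\,.
\end{equation}
If it fails, the extremals of \eqref{CKN} exist and are not radial \cite{CW,FS}; see also \cite[Section 2]{DEL}. If it holds, Dolbeault, Esteban and Loss \cite{DEL} proved that $\mathcal U$ and its rescalings are the only positive solutions of finite energy.

For the unweighted critical equation no energy assumption is needed. Caffarelli, Gidas and Spruck \cite{CGS} classified the positive solutions both in $\RR^d$ and in $\RR^d\setminus\{0\}$ by moving planes. That method adapts to \eqref{eq} when $a\ge0$; see \cite{CC} and, for isolated singularities, \cite{HLW}. For $a<0$ the energy assumption has been removed by integral identities, for solutions in $\mathcal D^{a,b}_{\rm loc}(\RR^d)$ and in low intrinsic dimension. Ciraolo and Polvara \cite{CP} treat $\frac52<n\le5$ under the stronger condition $\alpha^2\le\frac{d-2}{n-2}$. Catino, Monticelli and Roncoroni \cite{CMR} reach the full range \eqref{FS} when $n<4$, and for larger $n$ under a pointwise bound at infinity. Our first result removes these restrictions.

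\begin{theorem}\label{t1}
Assume \eqref{FS} and let $u\in\mathcal D^{a,b}_{\rm loc}(\RR^d)$ be a positive solution of \eqref{eq}. Then $u=\mathcal U$, up to scaling.
\end{theorem}

Taken alone, Theorem \ref{t1} has a short proof: since $p<2^*$, a standard blow-up argument (Lemma \ref{bound}) gives $u\le C|x|^{a-a_c}$, which is the hypothesis of \cite[Corollary 1.3]{CMR}. Our main result goes further and drops every condition at the origin as well. It is the full analogue of the theorem of \cite{CGS}.

\begin{theorem}\label{t2}
Assume \eqref{FS} and let $u\in C^2(\RR^d\setminus\{0\})$ be a positive solution of \eqref{eq} in $\RR^d\setminus\{0\}$. Then $u$ is radial. More precisely, either $u=\mathcal U$ up to scaling, or $u$ is one of the Fowler solutions \eqref{fowler}.
\end{theorem}

By \cite{CW,FS}, both theorems are false whenever \eqref{FS} fails. As a consequence of Theorem \ref{t2} we obtain the asymptotic symmetry of isolated singularities.

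\begin{corollary}\label{cor}
Assume \eqref{FS}, let $u\in C^2(B_1\setminus\{0\})$ be a positive solution of \eqref{eq}, and let $\bar u$ be its spherical mean. Then $u(x)=(1+o(1))\,\bar u(|x|)$ as $x\to0$. Moreover, near the origin either $u$ is bounded, or $C^{-1}\le|x|^{a_c-a}u(x)\le C$.
\end{corollary}

The Bochner quantity used in \cite{DEL,CP,CMR} does not vanish on Fowler solutions, so the proof of Theorem \ref{t2} follows a different route. We keep from \cite{DEL} the pressure function $v$, written on the cylinder $\RR\times\Sp^{d-1}$, and impose on it three pointwise inequalities depending on a parameter $\ell$:
\begin{itemize}
\item a Lipschitz bound on each sphere, of the two-point type used in \cite{AC};
\item a gradient bound in the spirit of Modica \cite{Mod};
\item an upper bound for the Hessian, handled by the tensor maximum principle of \cite{Ham} with the refinement of \cite{An}.
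\end{itemize}
They hold for large $\ell$. Together they prevent each other from becoming equalities, so $\ell$ can be decreased to zero, which gives symmetry. When $d=2$ the Hessian bound is not needed, but the gradient bound has to be built from an ordinary differential equation. We use \cite{DEL} as a black box only for solutions of finite energy.

\section{Preliminaries}

\subsection{Notations and a priori bounds}
Let $m:=d-1$ and let $\mathcal C:=\RR\times\Sp^m$, with coordinates $(t,\omega)$ and metric $dt^2+g_\Sp$. From now on $\nabla$ and $\Delta$ refer to $\mathcal C$. Writing $u(x)=|x|^{a-a_c}\varphi(\log|x|,x/|x|)$, equation \eqref{eq} becomes
\begin{equation}\label{cyl}
-\Delta\varphi+\Lambda\varphi=\varphi^{p-1}.
\end{equation}
We denote by $\bar\varphi(t)$ the mean of $\varphi(t,\cdot)$. The Pohozaev invariant
$$
\mathcal E(\varphi):=\int_{\{t\}\times\Sp^m}\Big(\frac12\varphi_t^2-\frac12|\nabla_\omega\varphi|^2-\frac\Lambda2\varphi^2+\frac1p\varphi^p\Big)
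$$
does not depend on $t$. The next two lemmas are standard; compare \cite{PQS,KMPS}.

\begin{lemma}\label{bound}
Let $\varphi>0$ solve \eqref{cyl} in $\mathcal C$ (or in $\{t<0\}$). Then, in $\mathcal C$ (or in $\{t\le-1\}$),
$$
\varphi\le C,\qquad C^{-1}\bar\varphi\le\varphi\le C\bar\varphi,\qquad|\nabla\varphi|\le C\varphi .
$$
\end{lemma}

\begin{proof}
Suppose that $\varphi$ is unbounded, at positive distance from the boundary if there is one. The doubling lemma \cite[Lemma 5.1]{PQS} gives points $x_i$ such that $M_i:=\varphi(x_i)^{(p-2)/2}\to\infty$ and $\varphi^{(p-2)/2}\le2M_i$ on the ball of centre $x_i$ and radius $i/M_i$. Rescaling, we obtain a positive solution of $-\Delta U=U^{p-1}$ in $\RR^d$. There is none for $p<2^*$, by \cite{GS}. The other bounds follow from the Harnack inequality and elliptic estimates.
\end{proof}

\begin{lemma}\label{ends}
In the same setting, suppose that $\bar\varphi(t_i)\to0$ along a sequence $t_i$ going to one end of the cylinder. Then a subsequence of $\varphi(\cdot+t_i)/\bar\varphi(t_i)$ converges in $C^2_{\rm loc}$ to a function of $t$ alone. Moreover $\mathcal E(\varphi)=0$, and $\varphi\le Ce^{-\sqrt\Lambda|t|}$ on that end.
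\end{lemma}

\begin{proof}
By Lemma \ref{bound}, $\mathcal E(\varphi)=0$ and a subsequence converges to a positive solution of $\Delta\phi=\Lambda\phi$ in $\mathcal C$. The coefficient in $\phi$ of a spherical harmonic with eigenvalue $\lambda>0$ is a combination of $e^{\pm\sqrt{\Lambda+\lambda}\,t}$. It is bounded by $C\bar\phi\le Ce^{\sqrt\Lambda|t|}$, so it vanishes.

If $\bar\varphi$ did not tend to zero on that end, we could take the $t_i$ to be local minima of $\bar\varphi$. Then $\phi=\cosh(\sqrt\Lambda\,t)$ and $\mathcal E(\varphi)/\bar\varphi(t_i)^2\to-\frac\Lambda2|\Sp^m|$, a contradiction. Finally, $\bar\varphi''=(\Lambda-O(\bar\varphi^{p-2}))\bar\varphi$ gives first exponential decay, and then the stated rate.
\end{proof}

\subsection{The pressure function}\label{sp}
In the rest of this section \eqref{FS} holds, and $\varphi$ solves \eqref{cyl} in $\mathcal C$ with $\inf\varphi>0$. Set
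$$
\ka:=\frac m{n-1}\in(0,1),\qquad\eps:=1-\ka,\qquad N:=n\ka=m+\ka,\qquad\delta:=\frac{n-2}n\Big(1-\frac{\alpha^2}\ka\Big).
$$
Condition \eqref{FS} says that $\delta\ge0$. The \emph{pressure function} $v:=\varphi^{-2/(n-2)}$ is bounded above and away from zero, has bounded derivatives of all orders, and solves
\begin{equation}\label{press}
v\Delta v=\frac n2\big(c_0+|\nabla v|^2\big)-\frac{n-2}2\alpha^2v^2,\qquad c_0=\frac4{n(n-2)} .
\end{equation}
Only the sign of $c_0$ will matter. With $V:=\ka v$ and $Q:=(\Delta v-V)/N$, this reads
\begin{equation}\label{sys}
\Delta v=NQ+V,\qquad2VQ=c_0+|\nabla v|^2-(1-\delta)\ka v^2 .
\end{equation}
Let $H:=\nabla^2v$, let $h$ be its restriction to $T\Sp^m$, and let $z:=\nabla_\omega v$ and $\beta:=\partial_tz$. Differentiating \eqref{sys} we get
\begin{equation}\label{dQ}
V\nabla Q=H\nabla v-E\nabla v,\qquad E:=(1-\delta)V+\ka Q .
\end{equation}
Given $\ell\ge\sup|z|$, we put
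$$
q:=\sqrt{\ell^2-|z|^2},\qquad s:=\frac qV,\qquad X:=q-Q,\qquad L:=\Delta-\frac nv\nabla_{\nabla v}\,.
$$
Tangent vectors are written $\zeta=\sigma+\tau\partial_t$ with $\sigma\in T\Sp^m$. For any vector $\zeta'$ the Ricci identity gives
\begin{equation}\label{cod}
\nabla_\zeta H(\zeta',\zeta)=\nabla_{\zeta'}H(\zeta,\zeta)+|\sigma|^2\,z\cdot\zeta'-(\sigma\cdot\zeta')(z\cdot\sigma).
\end{equation}

\begin{lemma}\label{ident}
The following identities hold, the first one where $q>0$:
\begin{align}
qLq&=-|\nabla q|^2-|h|^2-|\beta|^2+(1+NQ/v-N\delta)|z|^2,\label{Lq}\\
VLQ&=|H|^2-E\Delta v+(m-1)|z|^2-2\ka\nabla v\cdot\nabla Q+\ka\delta|\nabla v|^2,\label{LQ}\\
(LH)(\zeta,\zeta)&=\ka H(\zeta,\zeta)+2(m-1)H(\sigma,\zeta)-2|\sigma|^2\tr h+2h(\sigma,\sigma)\label{LH}\\
&\quad+\frac nv\Big[|H\zeta|^2-EH(\zeta,\zeta)+|\sigma|^2|z|^2-(z\cdot\sigma)^2-\ka(1-\delta)v_\zeta^2-2\ka v_\zeta Q_\zeta\Big].\notag
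\end{align}
\end{lemma}

\begin{proof}
The Ricci tensor of $\mathcal C$ is $(m-1)g_\Sp$, so $\Delta z=\nabla_\omega\Delta v+(m-1)z$. By \eqref{sys}, \eqref{dQ} and $n/v=N/V$, this gives $Lz=-(1+NQ/v-N\delta)z$, and \eqref{Lq} follows. Identity \eqref{LQ} is the divergence of \eqref{dQ}. For \eqref{LH} we use
$$
(\Delta H)(\zeta,\zeta)=\nabla^2(NQ+V)(\zeta,\zeta)+2(m-1)H(\sigma,\zeta)-2|\sigma|^2\tr h+2h(\sigma,\sigma),
$$
and compute $\nabla^2Q(\zeta,\zeta)$ by differentiating \eqref{dQ} and applying \eqref{cod} with $\zeta'=\nabla v$.
\end{proof}

\begin{lemma}\label{two}
If $|\nabla v(x)|=|\nabla v(x')|$ and $v(x)-v(x')=2\chi>0$, then
\begin{equation}\label{off}
\Delta v(x')-\Delta v(x)\le2\chi\Big(m+N\,\frac{Q(x')-\chi}{v(x)}\Big).
\end{equation}
At a critical point of $|z|^2$ we have
\begin{equation}\label{diag}
z\cdot\nabla\Delta v=-|z|^2\,(m+NQ/v-N\delta).
\end{equation}
\end{lemma}

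\begin{proof}
By \eqref{sys}, $2vQ+(1-\delta)v^2$ takes the same value at $x$ and $x'$. Hence
$$
v(x)\big(Q(x')-Q(x)\big)=\chi\big(2Q(x')+(1-\delta)(v(x)+v(x'))\big)\le2\chi\big(Q(x')-\chi+v(x)\big),
$$
which gives \eqref{off}. Identity \eqref{diag} follows from \eqref{dQ} and $Hz=0$.
\end{proof}

We shall bound $Q$ by functions of $v$ and $q$. Below, $e\in T\Sp^m$ is a unit vector with $z=|z|e$, and $y$, $k$ are defined by
$$
h(e,e)=q(1-y),\qquad\tr h=mk .
$$

\begin{lemma}\label{barrier}
Let $\Psi(v,q)$ be smooth and concave, with $\theta:=\Psi_q>0$ and $\mu:=\Psi_v\ge0$. Put $\Phi:=\Psi(v,q)-Q$ and $W:=q+\theta V$. At a point where $q>0$ and $\nabla\Phi=0$,
\begin{gather}
L\Phi\le\frac{|z|^2}qK_1+K_0+\mathcal H-\delta\Delta v-\frac{n-2}v\mu v_t^2,\label{LPhi}\\
\frac{W|z|^2}q\big(E+\mu V-W(1-y)\big)=v_t^2\big(E+\mu V-v_{tt}\big),\label{constr}
\end{gather}
where $\mathcal H:=\Psi_{vv}|\nabla v|^2+2\Psi_{vq}\nabla v\cdot\nabla q+\Psi_{qq}|\nabla q|^2\le0$ and
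\begin{align*}
K_1&:=\theta\big[2y-y^2-2\ka(1+\mu-\theta+\theta y)\big]+(m-\ka)\big(\theta Q/v-\mu s-\theta\delta\big)-(m-1)s,\\
K_0&:=\mu\Delta v-\frac mV\Big[(1+\theta/s)k^2+(V+\ka Q)(Q-2k)+m(k-Q)^2\Big].
\end{align*}
If $\nabla\Phi\ne0$, then \eqref{LPhi} holds up to an error $O(|\nabla\Phi|)$, locally uniformly in $\{q>0\}$.
\end{lemma}

\begin{proof}
We have $\nabla q=-Hz/q$, so $e\cdot\nabla q=-|z|(1-y)$. At the given point $\nabla Q=\theta\nabla q+\mu\nabla v$, and \eqref{dQ} gives
$$
\nabla v\cdot\nabla q=-\frac{Vz\cdot\nabla Q+E|z|^2}q=-\frac{|z|^2}q\big(V(\mu-\theta+\theta y)+E\big).
$$
Now insert \eqref{Lq} and \eqref{LQ} in $L\Phi=\theta Lq+\mu Lv-LQ+\mathcal H$, and use
$$
|\nabla q|^2\ge|z|^2(1-y)^2,\quad|H|^2\ge v_{tt}^2+|h|^2,\quad|h|^2\ge mk^2,\quad v_{tt}=V+\ka Q+m(Q-k).
$$
Since $(n-2)\ka=m-\ka$, this gives \eqref{LPhi}. The condition $\nabla\Phi=0$ entered only through the substitution for $\nabla Q$, whence the last assertion. Finally, \eqref{dQ} can be rewritten as $H(v_t\partial_t+Wz/q)=(E+\mu V)\nabla v$. Its scalar product with $v_t\partial_t-Wz/q$ is \eqref{constr}.
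\end{proof}

\subsection{A gradient estimate for \texorpdfstring{$d\ge3$}{d>2}}
Let $m\ge2$ and $\ell>0$. We fix
$$
\gamma:=\frac\eps{4+\ka},\qquad c:=\frac{\eps\sqrt\ka}6<\gamma,\qquad S:=\frac{m\eps\ell}{1+\ka},\qquad A:=v+q,\qquad B:=\ka A+S,
$$
and consider the three inequalities
\begin{align}
&v(t,\omega)-v(t,\omega')\le\ell\,|\omega-\omega'|,\tag{A}\label{A}\\
&Q\le\Psi(v,q):=q-\frac{3\gamma q^2}{3V+q}-\frac{c\ell^2}{A},\tag{B}\label{B}\\
&G:=q\,g_\Sp+B\,dt^2-H\ge0,\tag{C}\label{C}
\end{align}
where $|\omega-\omega'|$ is the distance in $\RR^d$. The function $\Psi$ is concave. If \eqref{B} holds, then $Q\le q$, and \eqref{sys} yields
\begin{equation}\label{size}
|\nabla v|^2\le\ka v(v+2q),\qquad\ell^2\le A(V+q)\le A^2,\qquad\frac{|z|^2}v=\frac{\ell^2-q^2}{A-q}\le(\ell+q)\frac\ell A\le2\ell .
\end{equation}

\begin{proposition}\label{pB}
If \eqref{B} and \eqref{C} hold in $\mathcal C$, then \eqref{B} is strict wherever $q>0$.
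\end{proposition}

\begin{proof}
Otherwise there is a point with $q>0$ at which $\Phi=0$, $\nabla\Phi=0$ and $L\Phi\ge0$. At this point set $M:=2+\ka$ and
\begin{gather*}
r:=\frac q{3V+q},\qquad\br:=1-r,\qquad f:=3\gamma r,\qquad g:=f(1+\br),\\
\mu_0:=9\ka\gamma r^2,\qquad\xi:=\frac{c\ell^2}A,\qquad\xi_1:=\frac\xi A .
\end{gather*}
Then $\br s=3r$, $f=\gamma\br s$, $\mu_0V=\ka f\br q$, and
$$
X=fq+\xi,\qquad\theta=1-g+\xi_1,\qquad\mu=\mu_0+\xi_1 .
$$
By \eqref{size}, $\xi\le c(V+q)$ and $\xi_1\le c$. Also $g\le\frac34\eps(1-\br^2)$ and $g\le\frac12\eps s$. Hence
\begin{equation}\label{facts}
\theta\ge\max\{\tfrac14,\br^2,1-\tfrac32r\},\qquad W\ge V+(1-\tfrac\eps2)q,\qquad Q\ge\tfrac14q-\xi\ge-cV .
\end{equation}

\emph{Step 1: the term $K_0$.} By \eqref{facts}, $V+\ka Q>0$ and $\varrho:=(V+MQ)/(\theta V+3q)\in(0,1]$. In particular $\Delta v\le\frac m2(V+MQ)$. In the bracket defining $K_0$ we replace $m(k-Q)^2$ by $2(k-Q)^2$ and minimize in $k$. The minimum is $\varrho V(\theta Q-q+\eps sQ)$, so
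$$
K_0\le\frac m2\varrho\big[\mu(\theta V+3q)-2(\theta Q-q+\eps sQ)\big]=\frac m2\varrho\,(I_0+I_1),
$$
where
\begin{align*}
I_0&:=\mu_0\big((1-g)V+3q\big)-2q\big[(\eps s-g)(1-f)-f\big],\\
I_1&:=\xi_1(\mu_0V+\theta V+q+2X)+2\xi(1-g+\eps s).
\end{align*}
Since $\eps s-g=\gamma s(4+\ka-\br-\br^2)$ and $(4+\ka)f=3\eps r$,
\begin{align*}
I_0&\le\gamma qs\big[\ka\br(1+8r)-2(4+\ka-2\br-\br^2-3\eps r)\big]\\
&=-\gamma qs\big[M+(2-\ka)r-(2-8\ka)r^2\big]\le-M\gamma q^2/V .
\end{align*}
Next, $\xi_1(\mu_0V+2fq)\le2g\xi$ and $\xi_1(\theta V+q+2\xi)\le(1+3c)\xi$. As $A=V(\ka^{-1}+s)$, $\ka(3+3c)\le M$ and $2\eps\le M$, we get
$$
I_1\le\xi(3+3c+2\eps s)\le Mc\ell^2/V .
$$
Thus $I_0+I_1\le M(c|z|^2-(\gamma-c)q^2)/V$. Moreover $Q\ge-c|z|^2/A$ by \eqref{facts}. Therefore
\begin{equation}\label{step1}
K_0<\frac m2Mc\,s\,\frac{|z|^2}q,\qquad-\Delta v\le-(m-2)Q\le(m-2)\,\theta\,\frac{|z|^2}q .
\end{equation}
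If $z=0$, then \eqref{LPhi} gives $L\Phi<0$. So we may assume $z\ne0$.

\emph{Step 2: a bound for $y$.} We claim that
\begin{equation}\label{ybound}
y\le N(\gamma+c)s+\frac{\ka\xi+\delta V}W .
\end{equation}
On the left of \eqref{constr} we have $E+\mu V-W(1-y)=Wy-\Upsilon-\ka\xi-\delta V$, where
$$
\Upsilon:=\eps q+\ka fq-(g+\mu_0)V=\gamma q(M+3r-r^2+3\ka r^2)\le M\gamma q(1+s/2)\le N\gamma sW .
$$
Here we used $s\ge3r(1+r)$ and \eqref{facts}. On the right, \eqref{C} gives $\tr h\le mq-qy$, so
$$
E+\mu V-v_{tt}\le\mu V+mX-qy\le N\gamma sq+N\xi-qy .
$$
Hence $y':=y-N\gamma s-(\ka\xi+\delta V)/W$ satisfies $W^2|z|^2y'\le qv_t^2(N\xi-qy')$. By \eqref{size} and \eqref{facts}, $\ka v_t^2\le(V+\ka q)^2\le W^2$. Therefore
$$
y'\le\frac{N\xi q}{\ka|z|^2+q^2}\le\frac{Ncq}{\ka A}\le Ncs,
$$
which is \eqref{ybound}.

\emph{Step 3: reduction to an elementary inequality.} Discarding the contribution of $c\ell^2/A$ to $\mathcal H$, keeping only the $e$-component, and using $\mathsf x^2\ge\mathsf x-\frac14$, we have
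$$
\mathcal H\le-\frac{2\gamma\br^3}V|\nabla q-\ka s\nabla v|^2\le-2\gamma\br s\,\frac{|z|^2}q\Big(\br+3\ka r-\br y-\frac14\Big).
$$
Also,
\begin{align*}
1+\mu-\theta&=\gamma\br s(1+\br+3\ka r),\\
\theta Q/v-\mu s&=s\big[\ka-3\ka\gamma r(1+\br+3r+\theta)-\eps\xi_1\big]-\theta\xi/v,
\end{align*}
and $(m-\ka)\ka-(m-1)=-\eps(m-1-\ka)$. We drop $-\theta y^2$ from $K_1$. Then \eqref{LPhi} and \eqref{step1} give
\begin{align}\label{main}
\frac q{|z|^2}L\Phi&\le\Sigma y-(2-\ka)\theta\Big(\frac\xi v+\delta\Big)+s\Big[\frac m2Mc-\eps(m-1-\ka)-(m-\ka)\eps\xi_1-\gamma J\Big],\\
J&:=2\ka\theta\br(1+\br+3\ka r)+3\ka(2-\ka)r(1+\br+3r+\theta)+2\br\big(\br+3\ka r-\tfrac14\big),\notag
\end{align}
where $\Sigma:=2\theta(1-\ka\theta)+6\gamma r\br>0$. We need two bounds for $\Sigma$. Since $\br^2\le\theta$ and $2g\le1+s/2$,
$$
\Sigma\le\theta(2\eps+2\ka g+2\gamma s)\le(2-\ka)\theta(1+s/2)\le(2-\ka)\theta\,W/V .
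$$
So, when \eqref{ybound} is inserted in \eqref{main}, its last term is absorbed by the second term of \eqref{main}. Expanding $\theta(1-\ka\theta)$ around $\theta=1$, we also have
$$
\Sigma\le\Sigma_0+2\eps\xi_1,\qquad\Sigma_0:=2\eps-2(1-2\ka)g+6\gamma r\br\le\eps\big(\tfrac{19}8+\tfrac32\ka^2\big).
$$
Let $U:=M(\gamma+c)$. From $\frac M{4+\ka}\le\frac12+\frac\ka8$ and $\frac{M\sqrt\ka}6\le\frac{\sqrt\ka}3+\frac\ka6\le\frac1{10}+\frac49\ka$ we get
\begin{equation}\label{U}
\frac\eps2\le U\le\eps\Big(\frac35+\frac47\ka\Big)\le\frac\eps2+\frac15,\qquad\gamma+c\le\frac25\eps .
\end{equation}
In particular $2N(\gamma+c)\le m-\ka$, so the term $2\eps\xi_1N(\gamma+c)$ is absorbed by $(m-\ka)\eps\xi_1$. We are left with
$$
\frac q{s|z|^2}L\Phi\le\big[\Sigma_0U+Mc-\eps^2-\gamma J\big]+(m-2)\Big[\Sigma_0(\gamma+c)+\frac{Mc}2-\eps\Big].
$$
The second bracket is at most $\eps\big(\frac{19}{20}\eps+\frac35\eps\ka^2+\frac14\sqrt\ka-1\big)$. This is nonpositive, because $\eps\ka\le\frac14$ and $\frac14\sqrt\ka\le\frac1{20}+\frac5{16}\ka$. The first bracket equals $\gamma(J_0-J_1)$, where
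$$
J_0:=\ka\eps+\frac{\sqrt\ka}6\big(24+2\ka-9\ka^2-2\ka^3\big),\qquad J_1:=J+6Ur(1-4\ka+2\ka r).
$$

\emph{Step 4: $J_0<J_1$.} On the one hand,
$$
J_0\le\ka-\ka^2+4.02\sqrt\ka\le1.35+4\ka-\ka^2 .
$$
On the other hand, \eqref{facts} gives $\theta(1+\br)\ge2-4r$ and $1+\br+3r+\theta\ge3+r/2$. Hence
$$
J\ge\frac32+4\ka+\Big(12\ka-9\ka^2-\frac72\Big)r+\Big(2+\frac72\ka\Big)r^2 .
$$
Write $U=\frac\eps2+U'$, with $U'\in[0,\frac15]$ by \eqref{U}. Using $1-4\ka\ge-4\ka^2$, we obtain
$$
J_1\ge\frac32+4\ka+\Big(2r^2-\frac r2\Big)+3\ka\eps(2r^2-r)+\Big[\frac72\ka r^2+6U'r(2\ka r-4\ka^2)\Big].
$$
The last three terms are at least $-\frac1{32}$, $-\frac3{32}$ and $-\ka^2$, respectively. Indeed the bracket is affine in $U'$, is nonnegative for $U'=0$, and equals $5.9\,\ka r^2-4.8\,\ka^2r\ge-\ka^3$ for $U'=\frac15$. Thus $J_1\ge1.375+4\ka-\ka^2>J_0$. We conclude that $L\Phi<0$, a contradiction.
\end{proof}

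\subsection{A Hessian estimate for \texorpdfstring{$d\ge3$}{d>2}}

\begin{proposition}\label{pC}
If \eqref{B} and \eqref{C} hold in $\mathcal C$, then $G$ is positive definite wherever $q>0$.
\end{proposition}

\begin{proof}
Suppose that $G\zeta=0$ for a unit vector $\zeta=\sigma+\tau\partial_t$ at a point where $q>0$. Let $D:=qg_\Sp-h$ be the restriction of $G$ to $T\Sp^m$, and set
\begin{gather*}
Z:=\frac zq,\qquad T:=G(\partial_t,\partial_t),\qquad\rho:=|\sigma|^2+\ka\tau^2=1-\eps\tau^2,\qquad P:=\tau v_t,\qquad w:=\sigma\cdot z,\\
F:=\tr G=NX+S,\qquad F_1:=NX+nS,\qquad F_2:=NX+n\eps q .
\end{gather*}
Note that $X\ge c\ell^2/A>0$ and $S\ge\sqrt{m-1}\,\eps\ell$, so that $0<F_2\le F_1$. We have
$$
H\zeta=q\sigma+B\tau\partial_t,\qquad\nabla q=GZ-z,\qquad q_\zeta=-w,\qquad D(\sigma,\sigma)=\tau^2T,\qquad\beta\cdot\sigma=\tau T,
$$
and, by \eqref{dQ},
$$
R:=N(Q_\zeta+w)=\frac{F_1P+F_2w}v+N\delta v_\zeta,\qquad v_\zeta=P+w .
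$$

\emph{Step 1: the second order condition.} Define $\mathcal Q$ by $q\mathcal Q=|GZ|^2+|D|^2+|\beta|^2$. Then \eqref{Lq}, \eqref{LH} and the relation $\Delta v=mq+B-F$ give
\begin{align*}
Lq&=2G(Z,Z)-\mathcal Q-mq+2(F-T)+\Big(\frac nv-\frac{F_2}{qv}-\frac{N\delta}q\Big)|z|^2,\\
\tau^2Lv&=\tau^2(mq+B-F)-\frac nv\big(P^2+\tau^2|z|^2\big),\\
(LH)(\zeta,\zeta)&=-mq|\sigma|^2+\ka B\tau^2+2|\sigma|^2F-2T-\frac{2v_\zeta R}v+N\delta\Big(H(\zeta,\zeta)+\frac{v_\zeta^2}v\Big)\\
&\quad+\frac1v\Big[|\sigma|^2qF_2+\tau^2BF_1+n|\sigma|^2|z|^2-n\eps w^2-NP^2\Big].
\end{align*}
Since $(LG)(\zeta,\zeta)=\rho Lq+\ka\tau^2Lv-(LH)(\zeta,\zeta)$, we obtain
\begin{align*}
(LG)(\zeta,\zeta)&=\rho\big(2G(Z,Z)-\mathcal Q\big)+\tau^2\Big(\ka F+2\eps T-\frac{BF_1}v\Big)+\frac{2v_\zeta R}v\\
&\quad-\frac1v\Big[F_2\Big(\frac{\rho|z|^2}q+|\sigma|^2q\Big)-n\eps w^2\Big]-N\delta\Big[\frac{\rho|z|^2}q+H(\zeta,\zeta)+\frac{v_\zeta^2}v\Big].
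\end{align*}
As $G\ge0$, we have $(\nabla G)(\zeta,\zeta)=0$. Combining this with \eqref{cod} for $\zeta'=Z$, and using $\operatorname{div}H=\nabla\Delta v+(m-1)z$, we find
$$
\nabla_\zeta G(\zeta,Z)=-\rho\,G(Z,Z),\qquad(\operatorname{div}G)(\zeta)=-R-\eps\tau q_t .
$$
Now extend $\zeta$ to a vector field such that, at the point, $\nabla_\eta\zeta=\rho(\zeta\cdot\eta)Z+\lambda\eta$ for every $\eta$, where
$$
\lambda:=\frac{P+\vartheta w}v,\qquad\vartheta:=\frac{F_1+F_2}{2F_1}\in[\tfrac12,1].
$$
The function $G(\zeta,\zeta)$ has a minimum there, so its Laplacian is nonnegative:
$$
0\le(LG)(\zeta,\zeta)-2\rho^2G(Z,Z)-4\lambda(R+\eps\tau q_t)+2\lambda^2F=\mathrm I+\mathrm{II}+\mathrm{III},
$$
where
\begin{align*}
\mathrm I&:=2\eps\tau^2\big(\rho G(Z,Z)+T\big)-4\lambda\eps\tau q_t-\rho\mathcal Q+\tau^2\Big(\ka F-\frac{BF_1}v\Big),\\
\mathrm{II}&:=\frac2{v^2}\Big[F(P+\vartheta w)^2-\frac{(F_1P+F_2w)^2}{F_1}\Big]-\frac1v\Big[F_2\Big(\frac{\rho|z|^2}q+|\sigma|^2q\Big)-n\eps w^2\Big],\\
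\mathrm{III}&:=N\delta\Big[\frac{v_\zeta\big(4(1-\vartheta)w-3v_\zeta\big)}v-\frac{\rho|z|^2}q-H(\zeta,\zeta)\Big].
\end{align*}
By \eqref{size}, $\mathrm{III}\le N\delta|\sigma|^2\big(\frac{|z|^2}{3v}-\frac{\ell^2}q\big)\le0$. We shall show that $\mathrm I\le0$, strictly if $\tau\ne0$, and that $\mathrm{II}\le0$, strictly if $\sigma\ne0$. This is the desired contradiction.

\emph{Step 2: the term $\mathrm I$.} We have $D(e,e)=qy\ge0$, $G(Z,Z)=|z|^2y/q$ and $q_t=G(Z,\partial_t)$. Since $G\ge0$ and $G\zeta=0$, also $T\le|\sigma|^2F$. Hence $\tr D\ge\tau^2F\ge\sqrt{m-1}\,\eps\tau^2\ell$, and
$$
q\mathcal Q\ge q_t^2+|\beta|^2+\ell^2y^2+\frac{(\tr D-qy)^2}{m-1}\ge q_t^2+|\beta|^2+\ell^2y^2+\eps^2\tau^4\ell^2-2\eps\tau^2\ell qy .
$$
Maximizing separately in $y$, $|\beta|$ and $q_t$, and using $|\tau|T\le|\sigma||\beta|$, we get
\begin{gather*}
2\eps\tau^2(|z|^2+\ell q)y-\ell^2y^2-\eps^2\tau^4\ell^2\le\eps^2\tau^4q(\ell-q)\Big(2+\frac{q(\ell-q)}{\ell^2}\Big)\le\frac94\eps^2\tau^4q(\ell-q),\\
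2\eps\tau^2T-\frac{\rho|\beta|^2}q\le\frac{\eps^2\tau^2q|\sigma|^2}\rho,\qquad-4\lambda\eps\tau q_t-\frac{\rho q_t^2}q\le\frac{4\eps^2\tau^2q\lambda^2}\rho .
\end{gather*}
By \eqref{size}, $\lambda^2\le\ka(1+2q/v)$. Furthermore $\rho\ge\ka$ and $(|\sigma|^2+4\ka)/\rho\le\max\{4,1+4\ka\}\le4+\ka^2$. Finally $B\ge V+q$, so $\ka F-BF_1/v\le-S(m+nq/v)$. Altogether,
$$
\mathrm I\le\tau^2\Big[\eps^2(4+\ka^2)\ell-mS+\frac qv\big(8\eps^2q-nS\big)\Big].
$$
The bracket is negative. Indeed $m\ge2$ and $n\ge1+2/\ka$, while $(1-\ka^2)(4+\ka^2)<4$ and $4\ka(1-\ka^2)\le2$.

\emph{Step 3: the term $\mathrm{II}$.} Maximizing in $P$, the first term of $\mathrm{II}$ is at most
$$
\frac{w^2}{2v^2}\,\frac{F(F_1-F_2)^2}{F_1(F_1-F)}\le\frac{w^2}{2v^2}\,\frac{n^2S}{n-1}\,\frac{NX+S}{NX+nS}\le\frac{w^2}{2v^2}\Big(NX+\frac{nS}{n-1}\Big).
$$
Since $w^2\le|\sigma|^2|z|^2$ and $\rho\ge|\sigma|^2$, it follows that
$$
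\mathrm{II}\le\frac{N|\sigma|^2}v\Big[\frac{|z|^2}{2v}\Big(X+\frac{\eps\ell}{1+\ka}\Big)-\frac{X\ell^2}q-\frac{\eps q^2}\ka\Big].
$$
By \eqref{size} we may replace $|z|^2/v$ by $(\ell+q)\ell/A$. The coefficient of $X$ is then nonpositive, so we may replace $X$ by $c\ell^2/A$. Write $q=\sqrt\ka\,\ell\,\mathsf x$. As $\ell\le A$, the bracket is at most
$$
\frac{\eps\ell^3}A\Big[\frac{1+\sqrt\ka\,\mathsf x}2\,\Gamma-\Big(\frac1{6\mathsf x}+\mathsf x^2\Big)\Big],\qquad\Gamma:=\frac1{1+\ka}+\frac{\sqrt\ka}6 .
$$
We have $(1+\frac12\sqrt\ka)\Gamma\le\frac{1+\frac23\sqrt\ka+\frac13\ka}{1+\ka}\le\frac87$, whereas $\frac1{6\mathsf x}+\mathsf x^2\ge(\frac3{16})^{1/3}>\frac47$. So the last bracket is negative for $\mathsf x\le\frac12$. For $\mathsf x\ge\frac12$ it is nonincreasing, because $\frac12\sqrt\ka\,\Gamma\le\frac13\le2\mathsf x-\frac1{6\mathsf x^2}$. This completes the proof.
\end{proof}

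\subsection{A gradient estimate for \texorpdfstring{$d=2$}{d=2}}\label{s2}
Let $m=1$. We lift $v$ to $\RR^2$ and replace it by $v(\lambda\,\cdot)$, with $\lambda=\sqrt\ka/\alpha\ge1$. In \eqref{press} this replaces $\alpha^2$ by $\ka$ and multiplies $c_0$ by $\lambda^2$. So we may assume that $\delta=0$ and that $v$ is periodic in $\omega$, with period at most $2\pi$. The local computations of Subsection \ref{sp} are unaffected.

For a function $\psi(s)$ we write $\theta:=\psi'$, $j:=\psi/s-\theta$ and $\eta:=\theta+\eps j$.

\begin{lemma}\label{ode}
There is $\psi\in C^\infty([0,\infty))$ with $\psi(0)=0$, $\psi'(0)=1$, $\psi'>0$ and $\psi''<0$, such that $0<j<s$ for $s>0$ and
\begin{equation}\label{ODE}
\eta\,(s+\theta)=1+\ka s(\theta+2j),\qquad s\psi''=-\frac{\eps\theta(s-j)}{\eta+\ka\theta+2\ka s}.
\end{equation}
If $\psi$ is bounded, then $(1-3\ka)\sup\psi=1$.
\end{lemma}

\begin{proof}
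The second equation is the derivative of the first. In terms of $\phi:=\psi/s$ we have $j=-s\phi'$ and $\theta=\phi-j$. Near $(s,\phi,j)=(0,1,0)$ the first equation can be solved for $j$, and becomes
$$
s\phi'=-\frac{\eps s+2(\phi-1)}{1+\ka}+O\big(s^2+(\phi-1)^2\big),
$$
with analytic right-hand side. The coefficient of $\phi-1$ is not a positive integer. By the Briot--Bouquet theorem (see \cite{Hille}) there is thus an analytic solution, and $\phi=1-\frac\eps{3+\ka}s+O(s^2)$. For small $s>0$ it satisfies $\theta>0$ and $0<j<s$.

We continue it by the second equation. As long as these inequalities hold, we have $0<-\theta'\le\frac{\eps}{2\ka s}\theta$ and $(sj)'=-s\psi''>0$, so $\theta$ and $j$ stay positive. At a first point where $j=s$ we would have $j'=-1$, which is impossible. Hence the solution is global. If $\psi$ is bounded, then $s\theta\to0$ and $sj\to\sup\psi$ by concavity, and the first equation gives the last claim.
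\end{proof}

\begin{proposition}\label{p2}
For every $\ell\ge\sup|z|$ we have $Q\le\Psi(v,q):=V\psi(q/V)$.
\end{proposition}

\begin{proof}
Limits of translates of $v$ solve the same equation with the same bounds. Passing to such a limit, we may assume that the extrema considered below are attained.

\emph{Step 1: $\lambda:=\sup Q/V<\sup\psi$.} Otherwise $\lambda>0$ and $(1-3\ka)\lambda\ge1$. The function $\Phi:=\lambda V-Q\ge0$ vanishes somewhere. By \eqref{LQ}, up to errors $O(\Phi+|\nabla\Phi|)$,
$$
VL\Phi=V(1+2\ka\lambda)\Delta v-|H|^2-\eps\ka\lambda|\nabla v|^2,\qquad\Delta v=V(1+N\lambda)\ge2V(1+2\ka\lambda).
$$
Since $|H|^2\ge\frac12(\Delta v)^2$, we get $VL\Phi\le-\eps\ka\lambda|\nabla v|^2+C(\Phi+|\nabla\Phi|)$. The strong maximum principle gives $\Phi\equiv0$, and then $\nabla v\equiv0$. This contradicts $\Delta v=V(1+N\lambda)>0$.

\emph{Step 2.} By Step 1 the claim holds for large $\ell$. If it failed for some $\ell>\sup|z|$, then for a larger $\ell$ the function $\Phi:=\Psi-Q$ would be nonnegative and would vanish at some point, with $q>0$ everywhere. We apply Lemma \ref{barrier}, with $\mu=\ka sj$ and $h=k=q(1-y)$. Note that $s\eta=\psi-\mu$, and that the first equation in \eqref{ODE} reads $\eta(s+\theta)=1+\mu+\ka\psi$. Hence, where $Q=\Psi$,
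$$
K_0=-q(\theta+2s)(1-y-\eta)^2,
$$
and \eqref{constr} becomes $(W^2z^2+q^2v_t^2)(1-y-\eta)=0$. Moreover,
$$
\mathcal H=\frac{\psi''}V|\nabla q-\ka s\nabla v|^2\le\frac{z^2}q\,s\psi''(1-y+\ka s)^2 .
$$
Let us evaluate $K:=K_1+s\psi''(1-y+\ka s)^2$ at $1-y=\eta$. From \eqref{ODE},
\begin{gather*}
1-\eta^2=s\big(\eps\theta+(1-3\ka)j\big)-\eps\eta j,\qquad1+\mu-\theta\eta=s\big(\eps\theta+(1-2\ka)j\big),\\
\frac{(\eta+\ka s)^2}{\eta+\ka\theta+2\ka s}\ge\eta-\ka\theta=\eps(\theta+j).
\end{gather*}
Therefore
$$
K\le\eps\theta\big[s\big(\eps\theta+(1-3\ka)j\big)-\eta j-(s-j)(\eta-\ka\theta)\big]-\eps\ka s^2j=-\eps\ka j(s+\theta)^2<0 .
$$
If $z\ne0$ at the zero of $\Phi$, then $1-y=\eta$ there, and $L\Phi<0$, a contradiction. If $z=0$, then near that point \eqref{LPhi} gives, for some constants $c_1,C>0$,
$$
L\Phi\le z^2\big(C|1-y-\eta|-c_1\big)-c_1(1-y-\eta)^2-c_1v_t^2+C(\Phi+|\nabla\Phi|).
$$
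In a smaller neighbourhood, $L\Phi\le-\frac{c_1}2|\nabla v|^2+C(\Phi+|\nabla\Phi|)$. As in Step 1, $\Phi$ and $\nabla v$ vanish there, which contradicts $\Delta v=N\Psi+V>0$. The case $\ell=\sup|z|$ follows by continuity.
\end{proof}

\section{Proofs of the results}

\subsection{Solutions bounded away from zero}

\begin{proposition}\label{key}
Assume \eqref{FS}. If $\varphi$ solves \eqref{cyl} in $\mathcal C$ and $\inf\varphi>0$, then $\varphi$ depends only on $t$.
\end{proposition}

\begin{proof}
Suppose that $z\not\equiv0$. Let $\mathcal K$ be the closure in $C^\infty_{\rm loc}$ of the translates of $v$ in $t$. It is a compact, translation invariant set of solutions of \eqref{press}.

\emph{The case $d\ge3$.} Inequalities \eqref{A}, \eqref{B} and \eqref{C} hold for all large $\ell$; for \eqref{B}, note that $\Psi\ge q/4-c\ell^2/q$ and $c<\frac14$. Let $\ell$ be the least number such that they hold for every larger value of the parameter. Since \eqref{A} implies $|z|\le\ell$, we have $\ell>0$. By continuity the three inequalities hold, with this $\ell$, for every element of $\mathcal K$. We show that they are strict. Let $v$ now denote any element of $\mathcal K$.

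Given a unit vector $e_0\in\RR^d$, let $Y(\omega):=e_0\cdot\omega$ and let $\mathcal R$ be the reflection across $e_0^\perp$. By \eqref{A},
$$
\Theta:=v-v\circ\mathcal R-2\ell Y\le0\quad\text{on }\{Y\ge0\},\qquad\Delta\Theta=\Delta v-(\Delta v)\circ\mathcal R+2m\ell Y .
$$

Suppose that $|z|=\ell$ at some point, and take $e_0=z/\ell$. Then $\Theta=Y\widetilde\Theta$, where $\widetilde\Theta\le0$ is smooth and vanishes at that point. There,
$$
2\big(e_0\cdot\nabla\Delta v+m\ell\big)=e_0\cdot\nabla\Delta\Theta=\Delta\widetilde\Theta+2\nabla^2\widetilde\Theta(e_0,e_0)\le0 .
$$
By \eqref{diag} this means $Q\ge\delta v\ge0$. But \eqref{B} with $q=0$ gives $Q<0$. Hence $|z|<\ell$, that is, $q>0$ everywhere.

Suppose next that equality holds in \eqref{A} at $x=(t,\omega)$ and $x'=(t,\omega')$, with $\omega\ne\omega'$. Take $e_0=(\omega-\omega')/|\omega-\omega'|$ and $\chi:=\ell Y(\omega)$, so that $x'=\mathcal Rx$ and $v(x)-v(x')=2\chi$. The first order conditions give $v_t(x)=v_t(x')$, and $z=\ell\nabla Y$ at both points. Thus $|\nabla v(x)|=|\nabla v(x')|$ and $q(x')=\chi$. Since $\Theta$ has a local maximum at $x$, we have $\Delta v(x')-\Delta v(x)\ge2m\chi$. By \eqref{off}, $Q(x')\ge q(x')$, which contradicts \eqref{B}.

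Finally, \eqref{B} and \eqref{C} are strict by Propositions \ref{pB} and \ref{pC}. By compactness of $\mathcal K$, all these strict inequalities are uniform. For \eqref{A} we use here that the supremum of the difference quotients is either attained or equal to $\max|z|$. So \eqref{A}, \eqref{B} and \eqref{C} persist when $\ell$ is slightly decreased, a contradiction.

\emph{The case $d=2$.} We normalize $v$ as in Subsection \ref{s2}. For small $\nu>0$ let $\chi_\nu(\varsigma):=\sin\varsigma-\nu\sin^3\varsigma$, and let $\ell$ be the least constant such that
\begin{equation}\label{mod}
|v(t,\omega+\varsigma)-v(t,\omega-\varsigma)|\le2\ell\chi_\nu(\varsigma)\qquad\text{for all }t,\omega\text{ and }0<\varsigma\le\pi/2 .
\end{equation}
Then $\sup|z|\le\ell\le C\sup|z|$, with $C$ independent of $\nu$. Since the period is at most $2\pi$, \eqref{mod} remains true for $\varsigma$ slightly larger than $\pi/2$. We pass to an element of $\mathcal K$ and reflect $\omega$ if necessary. Then either $z=\ell$ at some point, or $v(x)-v(x')=2\ell\chi_\nu(\varsigma)$ for some $x=(t,\omega+\varsigma)$ and $x'=(t,\omega-\varsigma)$ with $0<\varsigma\le\pi/2$.

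In the first case $z_{tt}\le0$ at that point, and expanding \eqref{mod} in $\varsigma$ gives $z_{\omega\omega}\le-(1+6\nu)\ell$. By \eqref{diag}, $NQ/v\ge6\nu$. But $q=0$, so $Q\le0$ by Proposition \ref{p2}, a contradiction.

In the second case $v_t(x)=v_t(x')$, $z(x)=z(x')=\ell\chi_\nu'(\varsigma)$ and $\Delta v(x)-\Delta v(x')\le2\ell\chi_\nu''(\varsigma)$. With $Y:=\sin\varsigma$, inequality \eqref{off} gives
$$
\nu\,\frac{6-8Y^2}{1-\nu Y^2}=-\frac{\chi_\nu''+\chi_\nu}{\chi_\nu}\le N\,\frac{Q(x')-\ell\chi_\nu}{v(x)} .
$$
Now $q(x')=\ell\sqrt{1-\chi_\nu'^2}\le(1+3\nu)\ell Y$. The function $\Psi$ is increasing in $q$, and $\Psi\le q-c_1q^2$ in the bounded range of $(v,q)$ under consideration, because $\psi''<0$. So Proposition \ref{p2} yields $Q(x')-\ell\chi_\nu\le4\nu\ell Y-c_1\ell^2Y^2$. Thus
$$
6\nu-C\nu Y^2\le C\nu Y-c_2Y^2,
$$
with $c_2,C>0$ independent of $\nu$. For small $\nu$ this is false for every $Y\in[0,1]$.
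\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Let $\varphi$ correspond to $u$. We recall the positive solutions of $-\varphi''+\Lambda\varphi=\varphi^{p-1}$ on $\RR$. Those with $\mathcal E=0$ are the translates of the profile of $\mathcal U$, which tends to zero at both ends. All the others are periodic or constant, and have $\mathcal E<0$.

If $\inf\varphi>0$, then $u$ is a Fowler solution by Proposition \ref{key}. Otherwise, by Lemmas \ref{bound} and \ref{ends}, $\mathcal E(\varphi)=0$ and $\varphi$ decays exponentially at one end. Suppose that $\liminf\bar\varphi>0$ at the other end. A sequence of translates of $\varphi$ then converges to a solution in $\mathcal C$ with positive infimum and $\mathcal E=0$. By Proposition \ref{key} this limit depends only on $t$, which is impossible.

So Lemma \ref{ends} applies at both ends, and $\varphi\in H^1(\mathcal C)$. By \cite[Theorem 1.2 and Corollary 1.3]{DEL}, a positive solution of \eqref{cyl} in $H^1(\mathcal C)$ is a translate of the profile of $\mathcal U$ whenever $\Lambda\le4(d-1)/(p^2-4)$. This condition is equivalent to \eqref{FS}. Hence $u=\mathcal U$, up to scaling. \qed

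\subsection{Proof of Theorem \ref{t1}}
By elliptic regularity $u$ is smooth outside the origin, so Theorem \ref{t2} applies. For a Fowler solution,
$$
\int_{B_1}|x|^{-bp}u^p\,dx=\int_{\{t<0\}}\varphi^p=+\infty .
$$
Such a solution is not in $\mathcal D^{a,b}_{\rm loc}(\RR^d)$. Therefore $u=\mathcal U$, up to scaling. \qed

\subsection{Proof of Corollary \ref{cor}}
Here $\varphi$ solves \eqref{cyl} in $\{t<0\}$. If $\liminf_{t\to-\infty}\bar\varphi=0$, then Lemma \ref{ends} shows that $u$ is bounded near the origin. It also shows that every sequence $\varphi(\cdot+t_i)/\bar\varphi(t_i)$ with $t_i\to-\infty$ has a subsequence converging to a function of $t$ alone.

Otherwise, $C^{-1}\le\varphi\le C$ in $\{t\le-1\}$ by Lemma \ref{bound}. Every sequence $\varphi(\cdot+t_i)$ with $t_i\to-\infty$ then has a subsequence converging to a solution in $\mathcal C$ with positive infimum. This limit depends only on $t$, by Proposition \ref{key}.

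In both cases $\varphi/\bar\varphi\to1$ uniformly as $t\to-\infty$. \qed

\end{document}
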